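\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\def\cA{{\mathcal A}}
\def\CP{{\mathbb{CP}}}
\def\R{{\mathbb R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{On the existence of scalar-flat and extremal K\"ahler metrics on
$\CP^2\sharp k\overline{\CP^2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Calabi \cite{Calabi} proposed to look for a critical point of $\int s^2d\mu$ in
each K\"ahler class, where $s$ is the scalar curvature. On a compact complex
surface without holomorphic vector fields, such an extremal metric has constant
scalar curvature (it is cscK). The sign of $s$ is then that of $c_1\cdot[\omega]$,
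and the critical value is $32\pi^2\cA([\omega])$, where
\[
\cA([\omega])=\frac{(c_1\cdot[\omega])^2}{[\omega]^2}.
\]
The main problem is to decide which classes contain such a metric. The case
$c_1\cdot[\omega]=0$ is of special interest. It asks for a scalar-flat K\"ahler
metric, which is automatically anti-self-dual, and it goes back to Yau \cite{Yau}.

The blow-ups of $\CP^2$ are the standard test for this problem. For two points,
Chen--LeBrun--Weber and He treated a whole curve in the projectivized K\"ahler
cone.\\

\noindent{\bf Theorem A} \cite{CLW}, \cite{He} {\it On
$\CP^2\sharp2\overline{\CP^2}$, every K\"ahler class which gives the two blown-up
points the same weight contains an extremal metric.}\\

Their proof deforms the class and rules out bubbles. It depends on a bound for the
Sobolev constant, obtained when the normalized Calabi energy is less than
$\frac32c_1^2$. This condition is empty for $k\geq9$ points, and non-collapsing
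remains a hypothesis in the recent compactness theory \cite{ZZ}. The toric theory
\cite{Donaldson}, \cite{CLS} does not apply to four or more general points.

A K\"ahler class with $c_1\cdot[\omega]=0$ can exist on a blow-up of $\CP^2$ only
if $k\geq10$. Kim--LeBrun--Pontecorvo \cite{KLP} constructed scalar-flat metrics
for $k\geq14$, and Rollin--Singer reached the optimal number.\\

\noindent{\bf Theorem B} \cite{RS} {\it For every $k\geq10$, some $k$-fold iterated
blow-up of $\CP^2$ carries a scalar-flat K\"ahler metric.}\\

These metrics are obtained by gluing, so they are close to orbifold metrics. They
can be deformed \cite{LS}, but the construction does not say how far. There are also
existence criteria in terms of the $\alpha$- and $\delta$-invariants \cite{Dervan},
\cite{LSY}, \cite{Zhang}, \cite{CMG1}. They need $-K-\epsilon[\omega]$ to be nef for
some $\epsilon\geq0$, or $K+\epsilon[\omega]$ to be ample for a bounded $\epsilon$.
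The first is impossible when $c_1\cdot[\omega]=0$, and the second fails once an
exceptional curve is small.

In this paper we show that on a general surface the condition $c_1\cdot[\omega]=0$
is the only obstruction to a scalar-flat metric. We also obtain a region of positive
scalar curvature whose size does not depend on $k$. Below, ``very general'' means
outside a countable union of proper subvarieties of the configuration space. This
union does not depend on the K\"ahler class.

\begin{theo}\label{main}
Let $X$ be the blow-up of $\CP^2$ at $k$ very general points. Then every K\"ahler
class on $X$ with $c_1\cdot[\omega]=0$ contains a scalar-flat K\"ahler metric. More
generally, every K\"ahler class with
\begin{equation}\label{region}
0\leq c_1\cdot[\omega]\leq\sqrt{[\omega]^2}
\end{equation}
contains a unique cscK metric.
\end{theo}

Let $H$ be the class of a line and $E_1,\dots,E_k$ the exceptional curves. The
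classes in Theorem \ref{main} are described in Lemma \ref{general}. For $k=10$
\emph{every} class with $c_1\cdot[\omega]=0$, $[\omega]^2>0$ and $[\omega]\cdot H>0$
occurs, so the classes of scalar-flat metrics fill the cone over a hyperbolic
$9$-space. For $k\geq10$ the symmetric class $H-x(E_1+\dots+E_k)$ is cscK whenever
\begin{equation}\label{interval}
\frac{3-\sqrt{1-8/k}}{k+1}\leq x\leq\frac3k .
\end{equation}
There is also a consequence in which no complex structure is fixed.

\begin{theo}\label{symp}
Let $\omega$ be a symplectic form on $\CP^2\sharp k\overline{\CP^2}$, $k\geq9$,
which induces the standard orientation and satisfies \eqref{region}. Then $\omega$
is the K\"ahler form of a cscK metric. In particular, every symplectic form with
$c_1\cdot[\omega]=0$ is the K\"ahler form of a scalar-flat K\"ahler metric.
\end{theo}

Some upper bound in \eqref{region} is needed, because there are unstable classes
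already on del Pezzo surfaces \cite{CMG2}. We do not claim that ours is sharp, and
we do not treat classes with $c_1\cdot[\omega]<0$.

Both theorems come from the next statement. We write $K=-c_1$ for the canonical
class and $L$ for the K\"ahler class. A rational curve is irreducible and may be
singular.

\begin{prop}\label{key}
Let $X$ be a smooth projective rational surface and $L$ a K\"ahler class. Assume one
of the following.
\begin{enumerate}
\item[(i)] $K\cdot L=0$, and $K\cdot C\leq0$ for every rational curve $C\subset X$.
\item[(ii)] $0\leq-K\cdot L\leq\sqrt{L^2}$, and $K\cdot C<0$ for every rational curve
$C\subset X$.
\end{enumerate}
Then $L$ contains a unique cscK metric.
\end{prop}

We prove this by checking a stability condition, and no continuity path is used. The
stability invariant is an integral over a one-parameter family of divisors on a
blow-up of $X$. If such a divisor contains an irrational curve, the adjoint system of
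that curve makes the integrand nonnegative. Otherwise all its components are
rational, and the hypothesis on $X$ applies to them. In particular we need to know
nothing about negative curves of higher genus, whose existence is the subject of
Nagata's conjecture.\\

Recall the valuative form of stability due to Boucksom--Jonsson \cite{BJ}. Since
$h^{2,0}(X)=0$, the K\"ahler classes are the real ample classes. Let
$\pi:Y\to X$ be a composition of point blow-ups. For a prime divisor $G$ on $Y$ put
$A(G)=1+\ord_G(K_Y-\pi^*K)$. A \emph{divisorial measure} is a probability measure
\[
\xi=\sum_{j=0}^l\xi_j\delta_{v_j},\qquad \xi_0\geq0,\quad \xi_1,\dots,\xi_l>0.
\]
Here $v_0$ is the trivial valuation, and $v_j=\lambda_j\ord_{G_j}$ for $j\geq1$ are
distinct valuations, with $\lambda_j>0$ and $G_j$ a prime divisor on some such $Y$.
Let $c=(c_0,\dots,c_l)$ be real numbers. If $\xi_0=0$ we set $c_0=+\infty$ and
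$\xi_0c_0=0$. Define
\[
D_t=\sum_Gd_G(t)\,G,\qquad
d_G(t)=\max_{j\geq1,\ G_j=G}\frac{(t-c_j)_+}{\lambda_j},
\]
where $G$ runs over the $G_j$, and
\[
S_L(c)=t_0+\frac1{L^2}\int_{t_0}^{c_0}\vol(\pi^*L-D_t)\,dt
\qquad\text{for any }t_0\leq\min c.
\]
The energy and the $\beta$-invariant of $\xi$ are
\[
\|\xi\|_L=\sup_c\Big(S_L(c)-\sum_{j=0}^l\xi_jc_j\Big),\qquad
\beta_L(\xi)=\sum_{j=1}^l\xi_j\lambda_jA(G_j)
+\frac{d}{ds}\Big|_{s=0}\|\xi\|_{L+sK}.
\]
The derivative exists by \cite{BJ}.\\

\noindent{\bf Theorem C} \cite{Li}, \cite{BJ}, \cite{MW} {\it Suppose there is
$\delta>0$ such that $\beta_L(\xi)\geq\delta\|\xi\|_L$ for every divisorial measure
$\xi$. Then $L$ contains a unique cscK metric.}\\

For rational $L$ this is the existence theorem of C.~Li \cite{Li}, in the formulation
of \cite{BJ}. For arbitrary K\"ahler classes it is due to
Mesquita-Piccione--Witt Nystr\"om \cite{MW}. Both rest on the estimates of
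Chen--Cheng \cite{CC}. See \cite{BJ2}, \cite{Trusiani} for the converse and for
other forms of the hypothesis.

Recall also the Zariski decomposition \cite{BKS}. Let $D$ be an effective
$\R$-divisor on $Y$ such that $\pi^*L-D$ is big. Among the $\R$-divisors $Z\geq D$
for which $P=\pi^*L-Z$ is nef, there is a smallest one. For this $Z$ we have
$\vol(\pi^*L-D)=P^2$, and $P\cdot G=0$ for every component $G$ of $Z-D$. The volume
is locally Lipschitz on $H^2(Y,\R)$. It is $C^1$ on the big cone, and its
differential at $\pi^*L-D$ is intersection with $2P$.

From now on we scale so that $L^2=1$, and we put $\mu=-K\cdot L$. Thus
$0\leq\mu\leq1$. To an effective $\R$-divisor $Z$ on $Y$, with $P=\pi^*L-Z$ nef and
big, we attach the numbers
\[
y=\sqrt{P^2},\qquad U=1-y^2,\qquad a=\pi^*L\cdot Z,\qquad p=P\cdot Z,\qquad
b=-\pi^*K\cdot Z,
\]
\[
e=\sum_{G\subset\supp Z}A(G)\,P\cdot G,
\]
and
\begin{equation}\label{h}
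h=e+\pi^*K\cdot P+\mu y^2=e+b-\mu U.
\end{equation}
The numbers $a,p,e$ are nonnegative. The Hodge index theorem gives
$1-a=\pi^*L\cdot P\geq y$. Hence
\begin{equation}\label{basic}
U=a+p\leq1,\qquad p\geq y(1-y),
\end{equation}
and we can define $r\geq0$ by
\begin{equation}\label{r}
r^2=(1-a)^2-y^2=p-a+a^2\leq U.
\end{equation}

Our first lemma expresses $\beta$ through $h$. It is a version for several valuations
of the formulas of Ross--Thomas \cite{RT} and Dervan--Legendre \cite{DL}. We may
assume $l\geq1$, since $\beta$ and the energy both vanish for $\delta_{v_0}$.

\begin{lemma}\label{formula}
There are $c$ with $\min c=0$ and $T\in(0,\infty)$ such that $\pi^*L-D_t$ is big for
$0\leq t<T$ and the following holds. Let $Z_t\geq D_t$ be the smallest divisor with
$P_t=\pi^*L-Z_t$ nef, and regard the numbers above as functions of $t$. Then
\[
\|\xi\|_L=2\int_0^Tp\,dt,\qquad \beta_L(\xi)\geq2\int_0^Th\,dt.
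\]
Moreover $Z_0=0$, the coefficients of $Z_t$ are nondecreasing and convex in $t$, and
$y$ is nonincreasing and concave.
\end{lemma}

\begin{proof}
The function $S_L(c)-\sum\xi_jc_j$ is continuous, and it is unchanged when a constant
is added to all $c_j$. The difference $S_L(c)-\min c$ is bounded above, because each
$G_j$ has finite pseudoeffective threshold. So the supremum is attained, at a point
$c$ with $\min c=0$. Let $T$ be the supremum of the $t\leq c_0$ for which
$\pi^*L-D_t$ is big. It is finite.

The divisor $D_t$ is nondecreasing and convex in $t$, and $D_0=0$. Thus if
$\pi^*L-D_t$ is pseudoeffective, then $\pi^*L-D_{t'}$ is big for $0\leq t'<t$. So for
almost every $t$ this class is either big or not pseudoeffective, and we may
differentiate $S$ under the integral sign, in $c$ and in $L$. By minimality, $Z_t$ is
also nondecreasing and convex. The assertion about $y$ follows, since the square root
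of the self-intersection is concave on the nef cone.

For $j\geq1$ let $I_j$ be the set of $t\in(0,T)$ with
$d_{G_j}(t)=(t-c_j)/\lambda_j>0$. Differentiating in $c_j$ at the maximum gives
\begin{equation}\label{xi}
\xi_j=\frac2{\lambda_j}\int_{I_j}P_t\cdot G_j\,dt.
\end{equation}
In particular $T>0$. For almost every $t$, each component $G$ of $D_t$ has exactly one
index $j$ with $G_j=G$ and $t\in I_j$. The components of $Z_t-D_t$ are orthogonal to
$P_t$. Therefore
\begin{equation}\label{entropy}
\sum_{j\geq1}\xi_j\lambda_jA(G_j)=2\int_0^Te\,dt,
\end{equation}
and
\begin{equation}\label{Uprime}
p(t)=\sum_Gd_G(t)\,P_t\cdot G,\qquad U'(t)=2\sum_Gd_G'(t)\,P_t\cdot G\quad\text{a.e.}
\end{equation}

On $I_j$ we have $t\,d_{G_j}'(t)-d_{G_j}(t)=c_j/\lambda_j$. With
$U(T)=\lim_{t\to T}U(t)$, equations \eqref{xi} and \eqref{Uprime} give
\[
\sum_{j\geq1}\xi_jc_j=\int_0^T(tU'-2p)\,dt=TU(T)-\int_0^T(U+2p)\,dt.
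\]
If $\xi_0>0$, differentiating in $c_0$ gives $\xi_0=\vol(\pi^*L-D_{c_0})$. Then
$c_0=T$ and $\xi_0=1-U(T)$. If $\xi_0=0$, then $U(T)=1$. In both cases
$\xi_0c_0=T(1-U(T))$. Since $S_L(c)=T-\int_0^TU\,dt$, we get
$\|\xi\|_L=2\int_0^Tp\,dt$.

Finally, $\|\xi\|_{L+sK}\geq S_{L+sK}(c)-\sum\xi_jc_j$, with equality at $s=0$. Hence
\[
\frac d{ds}\Big|_{s=0}\|\xi\|_{L+sK}\geq\frac d{ds}\Big|_{s=0}S_{L+sK}(c)
=2\int_0^T(\pi^*K\cdot P_t+\mu y^2)\,dt.
\]
Adding \eqref{entropy} proves the bound for $\beta_L(\xi)$.
\end{proof}

The next lemma is the place where the rationality of $X$ is used.

\begin{lemma}\label{irrational}
If $Z$ has a component which is not a rational curve, then $h\geq\mu y^2\geq0$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be such a component. It is not $\pi$-exceptional, so $A(\Gamma)=1$. We
have $\chi(\mathcal O_Y)=1$ and $h^2(K_Y+\Gamma)=h^0(-\Gamma)=0$. Riemann--Roch gives
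$h^0(K_Y+\Gamma)\geq p_a(\Gamma)\geq1$, and therefore $(K_Y+\Gamma)\cdot P\geq0$.

Let $G$ be a $\pi$-exceptional curve which is not a component of $Z$. Then
$0\leq P\cdot G=-Z\cdot G\leq0$. Summing over all exceptional curves $G$, we obtain
\[
0\leq(K_Y+\Gamma)\cdot P
=\pi^*K\cdot P+\sum_G(A(G)-1)\,P\cdot G+P\cdot\Gamma\leq\pi^*K\cdot P+e.
\]
Now use \eqref{h}.
\end{proof}

\begin{rem}
In case (i) of Proposition \ref{key} we already see that $h\geq0$ for every $Z$.
Indeed $\mu=0$, and if all components of $Z$ are rational then $b\geq0$. So $L$ is
semistable, and it remains only to make this uniform. The role of the genus in slope
stability was studied by Panov--Ross \cite{PR}. The complements of rational curves
enter in a related way in the work of Cheltsov--Park--Won on cylinders \cite{CPW}.
\end{rem}

We next bound the coefficients of $Z$. By Seshadri's criterion there is $\epsilon>0$
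such that $L\cdot C\geq\epsilon\mult_qC$ for all curves $C\subset X$ and all $q\in X$.

\begin{lemma}\label{coefficients}
For every prime divisor $G$ on $Y$,
\begin{equation}\label{coeff1}
\ord_GZ\leq A(G)\Big(\frac a\epsilon+\frac r2\Big).
\end{equation}
If every component $C$ of $\pi_*Z$ has $K\cdot C<0$, then also
\begin{equation}\label{coeff2}
\ord_GZ\leq A(G)\Big(b+\frac{a+r}2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\pi_*Z=\sum z_CC$, so that $a=\sum z_C\,L\cdot C$ and
$b=-\sum z_C\,K\cdot C$. If $G$ is not exceptional, then $A(G)=1$ and $\ord_GZ$ is a
coefficient $z_C$ or zero. Both bounds are then clear. So let $G$ be exceptional.

Let $F_i$ be the total transforms on $Y$ of the exceptional curves of the successive
blow-ups in $\pi$. Then $F_i\cdot F_j=-\delta_{ij}$ and
$Z=\pi^*\pi_*Z+\sum n_iF_i$ for some real $n_i$. By the Hodge index theorem,
\[
y^2+\sum n_i^2=(L-\pi_*Z)^2\leq(1-a)^2.
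\]
Thus $\sum n_i^2\leq r^2$. Put $w_i=\ord_GF_i$ and $A=A(G)=1+\sum w_i$. Lemma
\ref{local} in the Appendix gives $\sum w_i^2\leq A^2/4$. Hence
\begin{equation}\label{split}
\ord_GZ\leq\sum_Cz_C\ord_G(\pi^*C)+\frac{Ar}2.
\end{equation}

Fix $C$, and let $m_i$ be the multiplicity of its strict transform at the center of
the $i$-th blow-up. Then $\ord_G(\pi^*C)=\sum w_im_i$. If $w_i\neq0$, the center lies
over the point $\pi(G)$, so $m_i\leq L\cdot C/\epsilon$. This proves \eqref{coeff1}.

Now suppose $K\cdot C\leq-1$. The genus formula and the Hodge index theorem give
\[
\sum m_i(m_i-1)\leq C^2+K\cdot C+2\leq(L\cdot C)^2+1.
\]
If some $m_i\geq2$, then $\sum(m_i-1)_+^2\leq\sum m_i(m_i-1)-1$. So in all cases
$\sum(m_i-1)_+^2\leq(L\cdot C)^2$. By the Cauchy--Schwarz inequality,
\[
\ord_G(\pi^*C)\leq\sum w_i+\sum w_i(m_i-1)_+\leq A+\frac A2\,L\cdot C
\leq A\Big(-K\cdot C+\frac{L\cdot C}2\Big).
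\]
Together with \eqref{split} this proves \eqref{coeff2}.
\end{proof}

The following lemma shows that $h$ is uniformly positive while $Z$ is small, and that
this range of $t$ carries a definite part of the energy.

\begin{lemma}\label{small}
There are $\epsilon_0\in(0,1)$ and $C_0>0$, depending only on $(X,L)$, such that
$h\geq p$ whenever $U\leq\epsilon_0$, and such that in Lemma \ref{formula}
\[
\int_0^Tp\,dt\leq C_0\int_{\{U\leq\epsilon_0\}}p\,dt.
\]
\end{lemma}

\begin{proof}
Choose $\Lambda\geq\mu$ with $\Lambda L-K$ ample. Then $b\geq-\Lambda a$, so
$h\geq e-2\Lambda U$. By \eqref{basic}, \eqref{r} and \eqref{coeff1} we have
$\ord_GZ\leq C_1\sqrt U\,A(G)$, where $C_1=\epsilon^{-1}+1/2$. Hence
\[
p=\sum_G\ord_G(Z)\,P\cdot G\leq C_1\sqrt U\,e.
\]
If $y\geq1/2$, then $p\geq y(1-y)\geq U/3$, and so $e\geq\sqrt U/(3C_1)$. When $U$ is
small enough this gives $e\geq(2\Lambda+1)U$, and then $h\geq U\geq p$. This fixes
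$\epsilon_0$.

Put $y_1=\sqrt{1-\epsilon_0}$. If $y\geq y_1$ on $[0,T)$, the second assertion is
trivial. Otherwise choose $t_2<t_1$ with $y(t_2)=(1+y_1)/2$ and $y(t_1)=y_1$. Since
$y$ is concave and positive,
\[
T-t_1\leq\frac{2(t_1-t_2)}{1-y_1}.
\]
By \eqref{basic}, $p\leq1$ everywhere and $p\geq y_1(1-y_1)/2$ on $[t_2,t_1]$. Thus
$\int_{t_1}^Tp\,dt$ is at most $4y_1^{-1}(1-y_1)^{-2}\int_{t_2}^{t_1}p\,dt$.
\end{proof}

When $\mu>0$, the function $h$ need not be nonnegative. We can still estimate its
integral. The argument resembles the $\alpha$-invariant criteria, with
\eqref{coeff2} in place of a lower bound for $\alpha$. The extra term $b$ in
\eqref{coeff2} is paid for by the term $b$ in \eqref{h}.

\begin{lemma}\label{rational}
Let $0<\tau\leq T$. Suppose that for $t<\tau$ every component $C$ of $\pi_*Z_t$ has
$K\cdot C<0$. Then
\[
\int_0^\tau h\,dt\geq\frac14\int_0^\tau p\,dt.
\]
\end{lemma}

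\begin{proof}
Denote by $\bar a,\bar b,\bar e,\bar p,\bar h$ the integrals over $[0,\tau)$, and put
\[
I=\int_0^\tau(U+2p)\,dt=\bar a+3\bar p,\qquad \sigma=b+\frac{a+r}2.
\]
Note that $b\geq0$ on $[0,\tau)$ and that $\sigma(0)=0$. Fix $t\in[0,\tau)$. By the
convexity of $d_G$ and by \eqref{coeff2}, for almost every $s$,
\[
d_G(s)+(t-s)\,d_G'(s)\leq d_G(t)\leq\ord_GZ_t\leq A(G)\,\sigma(t).
\]
Multiply by $2P_s\cdot G$, sum over the components $G$ of $D_s$, and integrate over
$s\in[0,\tau)$. Using \eqref{Uprime} we obtain
\[
2\bar e\,\sigma(t)\geq2\bar p+\int_0^\tau(t-s)U'(s)\,ds
=I-(\tau-t)U(\tau)\geq I-(\tau-t).
\]
Taking $t=0$ shows that $I\leq\tau$. If $\bar e=0$, letting $t\to\tau$ shows that
$I=0$. Then $U$ and $p$ vanish, and $h\geq0$. So assume $\bar e>0$. Integrating the
last inequality over $[\tau-I,\tau)$ gives
\begin{equation}\label{b}
2\bar b\geq\frac{I^2}{2\bar e}-\int_{\tau-I}^\tau(a+r)\,dt.
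\end{equation}

The function $a$ is convex, with $a(0)=0$ and $0\leq a\leq1$. By Lemma \ref{convex}
in the Appendix, $\int_0^\tau a^2dt\leq\frac23\bar a$. So \eqref{r} gives
$\int_0^\tau r^2dt\leq\bar p-\bar a/3$. Two applications of the Cauchy--Schwarz
inequality yield
\[
\int_{\tau-I}^\tau(a+r)\,dt\leq\bar a+\sqrt{I\Big(\bar p-\frac{\bar a}3\Big)}
=\bar a+\frac1{\sqrt3}\sqrt{9\bar p^2-\bar a^2}\leq2\sqrt3\,\bar p.
\]
Now combine \eqref{h}, \eqref{b}, the bound $\mu\leq1$, and
$2\bar e+I^2/(2\bar e)\geq2I$. We get
\[
2\bar h=2\bar e+2\bar b-2\mu(\bar a+\bar p)
\geq2(\bar a+3\bar p)-2\sqrt3\,\bar p-2(\bar a+\bar p)=(4-2\sqrt3)\,\bar p.
\]
Since $4-2\sqrt3>1/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\xi$ be a divisorial measure, and let $Z_t$ be as in Lemma \ref{formula}. We
claim that
\begin{equation}\label{claim}
\int_0^Th\,dt\geq\frac14\int_{\{U\leq\epsilon_0\}}p\,dt.
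\end{equation}
In case (i) we have $h\geq0$ for all $t$, by Lemma \ref{irrational} and the remark
after it. Also $h\geq p$ where $U\leq\epsilon_0$, by Lemma \ref{small}. This gives
\eqref{claim}.

In case (ii), let $\tau$ be the supremum of the $t<T$ for which all components of
$Z_t$ are rational. Since $Z_t$ is nondecreasing, Lemma \ref{rational} applies on
$[0,\tau)$ if $\tau>0$, and Lemma \ref{irrational} gives $h\geq0$ on $(\tau,T)$. On
the part of $(\tau,T)$ where $U\leq\epsilon_0$ we have $h\geq p$. This again gives
\eqref{claim}.

By Lemmas \ref{formula} and \ref{small}, $\beta_L(\xi)\geq\|\xi\|_L/(4C_0)$. The
constant does not depend on $\xi$, so Theorem C applies.
\end{proof}

It remains to check the hypothesis for very general blow-ups and to identify the
K\"ahler classes. The facts we need are known. We include the proof, which uses
specialization to a cubic as in de Fernex \cite{deFernex}. Call a class
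\emph{exceptional} if it is the class of a $(-1)$-curve on the blow-up of $\CP^2$ at
some $k$ distinct points.

\begin{lemma}\label{general}
Let $X$ be the blow-up of $\CP^2$ at $k$ very general points. Then $K\cdot C<0$ for
every rational curve $C\subset X$. Moreover, a class $L\in H^2(X,\R)$ is K\"ahler if
$L^2>0$, $L\cdot H>0$, $K\cdot L\leq0$, and $L\cdot E>0$ for all exceptional
classes $E$.
\end{lemma}

\begin{proof}
Consider the family of blow-ups at $k$ distinct ordered points. For each integral
class $\gamma$, the locus where $\gamma$ is effective is Zariski closed. So is the
locus where $\gamma$ is the class of a stable map of genus zero. Choose $X$ outside
all those loci which are proper subsets. Then the class of a curve on $X$ is effective
on every member of the family. The class of a rational curve on $X$ is a sum of
classes of rational curves on every member.

Take a smooth cubic, with a flex as origin, and $k$ points on it which are linearly
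independent over $\mathbb Z$. Let $X_0$ be their blow-up and $\Sigma\in|-K|$ the
strict transform of the cubic. The restriction map
$\mathrm{Pic}(X_0)\to\mathrm{Pic}(\Sigma)$ is injective. So every irreducible curve
$C\neq\Sigma$ on $X_0$ meets $\Sigma$, and has $K\cdot C<0$. As $\Sigma$ is not
rational, the first assertion follows.

Let $L$ be as in the statement, and let $C\neq\Sigma$ be an irreducible curve on
$X_0$. If $C^2<0$, then $C$ is a $(-1)$-curve by adjunction, so $L\cdot C>0$. If
$C^2\geq0$, then $L\cdot C>0$ by the Hodge index theorem. Also $L\cdot\Sigma\geq0$.
Hence $L$ is positive on every curve of $X$, unless $K\cdot L=0$ and the curve lies in
$|-mK|$ for some $m\geq1$.

In that case $K^2<0$, so $k\geq10$. Blow up nine independent points of the cubic. The
only member of $|-mK|$ on this surface is $m\Sigma$, because the normal bundle of
$\Sigma$ has degree zero and is not torsion. If the remaining points are taken off the
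cubic, then $|-mK|$ is empty. So it is empty on $X$ as well. Thus $L$ is ample, by the
Nakai--Moishezon criterion for real classes \cite{CP}.
\end{proof}

Theorem \ref{main} follows from Proposition \ref{key}(ii) and Lemma \ref{general}.

The two examples after Theorem \ref{main} are checked as follows. An exceptional class
$E$ satisfies $E^2=K\cdot E=-1$ and $d=E\cdot H\geq0$. If $k=10$, then $(E-K)^2=0$ and
$(E-K)\cdot H>0$. So $L\cdot E=L\cdot(E-K)>0$ whenever $K\cdot L=0$, $L^2>0$ and
$L\cdot H>0$. For $L=H-x\sum E_i$ we have $L\cdot E=d(1-3x)+x$, which is positive for
$0<x\leq1/3$. For $k\geq10$, condition \eqref{region} for this class is
\eqref{interval}.

\begin{proof}[Proof of Theorem \ref{symp}]
We use three results on symplectic forms on rational surfaces, due to Li--Liu
\cite{LL} and McDuff \cite{McDuff} and based on the work of Taubes. First, after a
diffeomorphism the canonical class of $\omega$ is $K=-3H+\sum E_i$. Second, $[\omega]$
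is then positive on every exceptional class. Third, any two cohomologous symplectic
forms are diffeomorphic.

Since $H=(H-E_1-E_2)+E_1+E_2$, we have $[\omega]\cdot H>0$. By Lemma \ref{general},
$[\omega]$ is a K\"ahler class on a very general blow-up $X$. By Theorem \ref{main} it
contains a cscK form $\omega'$. Choose a diffeomorphism $\Psi$ with
$\Psi^*\omega'=\omega$, and pull back the complex structure of $X$ by $\Psi$.
\end{proof}

\section{Appendix}

We prove the two elementary inequalities used above. The first is a form of the
inequality of de Fernex--Ein--Musta\c t\u a \cite{dFEM} in dimension two.

\begin{lemma}\label{local}
With the notation of the proof of Lemma \ref{coefficients},
$\sum w_i^2\leq A(G)^2/4$ for every exceptional curve $G$.
\end{lemma}

\begin{proof}
Only the blow-ups at the successive centers $q_1,\dots,q_n$ of $G$ have $w_i\neq0$,
and we number them in this order. Then $w_i$ is the order along $G$ of the maximal
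ideal of $q_i$, and $w_n=1$. The log discrepancy of $G$ over the surface containing
$q_i$ is $A_i=1+\sum_{j\geq i}w_j$. We show by descending induction that
\[
\sum_{j\geq i}w_j^2\leq w_i(A_i-w_i).
\]
For $i=1$ the right side is at most $A(G)^2/4$, as required. For $i=n$ both sides are
equal to $1$.

Let $i<n$. Choose coordinates $z_1,z_2$ at $q_{i+1}$ such that $z_1=0$ is the
exceptional curve over $q_i$. Then $\ord_Gz_1=w_i\geq w_{i+1}$ and
$\ord_Gz_2\geq w_{i+1}$. The form $dz_1\wedge dz_2/(z_1z_2)$ has at most a simple pole
along $G$, so $A_{i+1}\geq w_i+w_{i+1}$. Since $A_i-w_i=A_{i+1}$, we get
\[
w_i(A_i-w_i)-w_i^2-w_{i+1}(A_{i+1}-w_{i+1})
=(w_i-w_{i+1})(A_{i+1}-w_i-w_{i+1})\geq0.
\]
This completes the induction.
\end{proof}

\begin{lemma}\label{convex}
If $a:[0,\tau)\to[0,1]$ is convex and $a(0)=0$, then
$\int_0^\tau a^2dt\leq\frac23\int_0^\tau a\,dt$.
\end{lemma}

\begin{proof}
Put $F(t)=\int_0^ta$. The graph of $a$ lies above its tangent line at $t$, and this
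line is nonpositive at $0$. Comparing $F(t)$ with the area of the triangle under the
tangent line gives $a(t)^2\leq2a'(t)F(t)$ for almost every $t$. Integrating by parts,
for $\tau'<\tau$,
\[
\int_0^{\tau'}a^2dt\leq2a(\tau')F(\tau')-2\int_0^{\tau'}a^2dt.
\]
Now use $a\leq1$ and let $\tau'\to\tau$.
\end{proof}

\end{document}
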